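\documentclass[a4paper,10pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
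\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{hyp}{Hypothesis}[section]
\newtheorem{exmpl}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Sharp equivariant spectral asymptotics for $h$-pseudodifferential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary compact symmetry group we expand the trace of a function of a symmetry-reduced $h$-pseudodifferential operator to all orders in integer powers of $h$. This sharpens the weak equivariant Weyl law of Weich \cite{Wei14}. At non-stationary energies we obtain the complete contribution of the period zero to the equivariant Gutzwiller formula, the strong Weyl law with optimal remainder and, if the relative periodic orbits have measure zero, a two-term Weyl law. No condition on the orbit types is needed. On closed manifolds our results remove the logarithm from Ramacher's Weyl law \cite{Ram16}, and they show that all logarithmic terms in the heat expansion of Brüning and Heintze \cite{BH84} vanish.
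\end{abstract}

\tableofcontents

\section{Introduction}

For small $h$, the eigenvalues of an $h$-pseudodifferential operator ($h$-PDO) $\hat H$ are governed by the classical mechanics of its symbol $H$. Weyl's law expresses their number through a volume in phase space, and Gutzwiller's formula describes the fluctuations around this volume through closed orbits. Without symmetries the accuracy of Weyl's law is well understood. At a non-critical energy the relative error is $\cO(h)$, by work of Hörmander \cite{Hor68} and Helffer-Robert \cite{HR83}. If the closed orbits have measure zero there is a second term, by work of Duistermaat-Guillemin \cite{DG75}, Ivrii \cite{Ivr80} and Petkov-Robert \cite{PR85}.

Suppose now that $\hat H$ commutes with a compact Lie group $G$ acting on the $n$-dimensional configuration space. The same questions then arise for the restriction $\hat H_\chi$ to the isotypic component of an irreducible character $\chi$. The role of the dimension is taken by $d=n-\kappa$, where $\kappa$ is the dimension of a principal orbit. The leading term of the counting function was found by Donnelly \cite{Don78} and Brüning-Heintze \cite{BH79}. Sharp remainders and trace formulae were obtained under assumptions which exclude singular orbits, see for instance Guillemin-Uribe \cite{GU90}, El Houakmi-Helffer \cite{EH91} and Cassanas \cite{Cas06}.

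Singular orbits make the critical sets of the relevant oscillatory integrals singular. Following earlier work with Cassanas \cite{CR09}, Ramacher \cite{Ram16,Ram17} partially resolved these singularities. For an elliptic operator of order $m$ on a closed manifold he obtained the remainder $\cO(\lambda^{(d-1)/m}(\log\lambda)^\Lambda)$, where $\Lambda$ depends on the orbit types. Weich \cite[Theorem 3.1]{Wei14} used this analysis to prove, for $h$-PDOs on $\R^n$ and test functions $f$, the weak Weyl law
\begin{equation}\label{eq:Weich}
 \Tr f(\hat H_\chi)=d_\chi(2\pi h)^{-d}\cL_0(f)+\cO\big(h^{1-d}\log(h^{-1})^\Lambda\big).
\end{equation}
He left open the strong law, in which $f$ is the indicator function of an interval. He also proved a Gutzwiller formula for general actions, from which the period zero is excluded \cite[Theorem 4.11]{Wei14}. Afterwards Küster and Ramacher \cite{KR15} counted the eigenvalues of Schrödinger operators on closed manifolds in windows of length $h^\delta$ with $\delta<1/(2\kappa+4)$.

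Less is known about higher order terms. For circle actions, the related Witten integrals have been expanded completely by Küster and Ramacher \cite{KR19}. For general groups, Brüning and Heintze \cite{BH84} expanded the equivariant heat trace in powers of $t^{1/2}$ and $\log t$. The logarithms were shown to be absent in special cases, such as connected groups of rank one \cite{BH84} and manifolds of constant curvature \cite{BS88}. Richardson conjectured that they never occur \cite[Conjecture 2.5]{Ric10}.

In this article we prove the following for every compact Lie group, both on $\R^n$ and on closed manifolds.
\begin{itemize}
\item Formula \eqref{eq:Weich} extends to a complete expansion $d_\chi\sum_{j\ge0}(2\pi h)^{j-d}\cL_j(f)$ without logarithms. For time reversal invariant operators, $\cL_1$ is an explicit sum over the codimension one strata of the orbit space (Theorem \ref{thm:weak}). The equivariant heat trace has no logarithmic terms (Corollary \ref{cor:heat}).
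\item Under Weich's $G$-non-stationary condition, which holds at almost every energy, the contribution of the period zero to the Gutzwiller formula has a complete expansion (Theorem \ref{thm:zero}).
\item Under the same condition the strong Weyl law holds with the optimal remainder $\cO(h^{1-d})$. It has a second term if the relative periodic orbits have measure zero (Theorem \ref{thm:strong}). Ramacher's remainder improves to $\cO(\lambda^{(d-1)/m})$ (Corollary \ref{cor:elliptic}).
\end{itemize}
The character $\chi$ is fixed throughout. Unlike \cite{KR15,Ram17}, we do not estimate how the constants depend on it.

We do not resolve any singularities. For a linear action, Weyl's integration formula and the Hermite basis turn the trace into finitely many sums over lattice points, which the Euler-Maclaurin formula expands in integer powers of $h$. Such expansions of lattice sums are well known \cite{GS07,BV15} and have been applied to spectral measures on toric varieties \cite{BGU07}. The individual sums may be much larger than the trace. We find the true order and the first two coefficients by induction over slices, using the invariance of the problem under dilations and under the flow of the harmonic oscillator. The step from weak to strong asymptotics follows Ivrii's strategy of combining an expansion for very short times with a propagation estimate, see \cite{Ivr98} and \cite[Chapter 12]{DS99}.

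\section{Definitions and Notations}

Throughout, $G$ is a compact Lie group with Lie algebra $\g$ and normalized Haar measure $dg$. The space $X$ is either a Euclidean vector space with an orthogonal $G$-action, or a closed connected Riemannian manifold with an isometric $G$-action. The group need not be connected and the action need not be effective. We put $n=\dim X$, write $z=(x,\xi)$ for points of $T^*X$, and identify vectors with covectors by the metric.

\subsection{Quantization and Hamilton operators}

We write $\Op_h$ for the standard and $\Op_h^w$ for the Weyl quantization. Let $W$ be a finite dimensional Hermitian vector space.

\begin{Def}[Operator class]
A family of operators on $L^2(X;W)$ is \emph{negligible} if its trace norm is $\cO(h^\infty)$. We write $A\equiv B$ if $A-B$ is negligible. The class $\Psi(X;W)$ consists of the families which agree, up to a negligible one, with a finite sum of operators of the form $\psi\Op_h(a)\psi'$ in local coordinates. Here $\psi,\psi'$ are cut-off functions and $a\sim\sum_{j\ge0}h^ja_j$ in $C_0^\infty(\R^{2n};\End W)$, with supports in a fixed compact set. We put $\Psi(X)=\Psi(X;\C)$.
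\end{Def}

We use the standard calculus of these operators \cite{DS99,Zw12}. Each $A\in\Psi(X;W)$ has a principal symbol $\sigma(A)$, a compact wave front set $\WF(A)\subset T^*X$, and trace norm $\cO(h^{-n})$. If $\sigma(A)=0$, then $h^{-1}A\in\Psi(X;W)$. On a vector space the class consists of the operators $\Op_h^w(a)$ with $a$ as above, up to negligible ones.

\begin{Def}[Even operators]
We call $A\in\Psi(X;W)$ \emph{even} if its full symbol in local coordinates satisfies $a_j(x,-\xi)=(-1)^ja_j(x,\xi)$ for all $j$.
\end{Def}

This is invariance under the formal substitution $(\xi,h)\mapsto(-\xi,-h)$. The formulae for composition, change of coordinates and change of quantization commute with this substitution, so all three operations preserve evenness.

The group acts on $L^2(X)$ by $(M(g)u)(x)=u(g^{-1}x)$. We need only the following properties of the Hamilton operator.

\begin{hyp}\label{hyp:H}
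$I\subset\R$ is an open interval and $H:T^*X\to\R$ is continuous, $G$-invariant and smooth on $H^{-1}(I)$. The set $H^{-1}(J)$ is compact for every compact $J\subset I$. The operators $\hat H=\hat H(h)$ are self-adjoint on $L^2(X)$ and commute with $G$. For every $f\in C_0^\infty(I)$,
\[
 f(\hat H)\in\Psi(X),\qquad \sigma(f(\hat H))=f\circ H,\qquad \WF(f(\hat H))\subset H^{-1}(\supp f).
\]
\end{hyp}

For small $h$ the spectrum in a compact subset of $I$ then consists of $\cO(h^{-n})$ eigenvalues, counted with multiplicity. We call $\hat H$ \emph{even} if all these $f(\hat H)$ are even. We denote the Hamilton vector field by $X_H$, its flow by $\Phi_t$, and the energy shell $H^{-1}(E)$ by $\Sigma_E$.

\begin{exmpl}[The setting of \cite{Wei14}]\label{ex:Weich}
Let $X=\R^n$ and $\hat H=\Op_h^w(H)$, where $H$ is smooth, invariant and bounded below. Assume that $\langle H\rangle=(1+H^2)^{1/2}$ is an order function, that $|\partial^\gamma H|\le C_\gamma\langle H\rangle$ for all $\gamma$, and that $H^{-1}([E_1-\varepsilon,E_2+\varepsilon])$ is compact for some $\varepsilon>0$. Hypothesis \ref{hyp:H} holds with $I=\,]E_1,E_2[$ by the functional calculus of Helffer and Robert \cite[Sections 4 and 5]{HR83}, see also \cite[Chapters 8 and 9]{DS99}. The symbol of $f(\hat H)$ is computed there from the composition formula. Hence $\hat H$ is even if $H(x,-\xi)=H(x,\xi)$.
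\end{exmpl}

\begin{exmpl}[Schrödinger operators]\label{ex:Schr}
Let $X$ be closed and $\hat H=-h^2\Delta+\cV+h^2\cV_1$ with smooth, real, invariant $\cV$ and $\cV_1$. The same calculus on manifolds \cite[Section 14.3]{Zw12} gives Hypothesis \ref{hyp:H} with $I=\R$ and $H=|\xi|^2+\cV$, and $\hat H$ is even.
\end{exmpl}

\begin{exmpl}[Elliptic operators]\label{ex:ell}
Let $X$ be closed and let $\cP$ be an invariant, self-adjoint, strictly positive, elliptic classical pseudodifferential operator of order $m>0$ with principal symbol $p$. Then $\hat H=h^m\cP$ satisfies Hypothesis \ref{hyp:H} with $H=p$ and $I=\,]0,\infty[$. Moreover, $f(\hat H)$ lies in $\Psi(X)$ and has principal symbol $f\circ p$ for every $f\in C_0^\infty(\R)$ which is constant near $0$.

This follows from the calculus of \cite{Str72} and \cite[Chapter XII, \S1]{Tay81}. For a symbol $\psi\in S^r(\R)$ it shows that $\psi(\cP^{1/m})$ is a pseudodifferential operator of order $r$ with full symbol
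\[
 \psi(p^{1/m})+\sum_{l\ge1}\sum_{k=1}^{2l}c_{kl}\,\psi^{(k)}(p^{1/m}),
\]
where $c_{kl}$ is homogeneous of degree $k-l$. The remainder after the terms $l<N$ has order $r-N$ and depends continuously on $\psi$. Apply this with $N=2r$ to $\psi(\lambda)=f(0)-f(|h\lambda|^m)$, which is $\cO(h^r)$ in $S^r(\R)$ for every $r\in\N$.
\end{exmpl}

\subsection{Orbit types and symmetry reduction}\label{sec:orbits}

For $\chi\in\hat G$ of dimension $d_\chi$ let $P_\chi=d_\chi\int_G\overline{\chi(g)}M(g)\,dg$, and let $\hat H_\chi$ be the restriction of $\hat H$ to the range $L^2_\chi(X)$ of this projector. It will be convenient to allow reducible representations. Given a finite dimensional unitary representation $(\pi,W)$, let
\[
 \Pi=\Pi_G=\int_GM(g)\otimes\pi(g)\,dg
\]
be the projector onto the invariants in $L^2(X;W)$. If $W=W_\chi$ is the dual of the representation $\pi_\chi$ with character $\chi$, then
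\begin{equation}\label{eq:PchiPi}
 \Tr(AP_\chi)=d_\chi\Tr\big((A\otimes1)\Pi\big),\qquad A\in\Psi(X).
\end{equation}
Averaging $A\in\Psi(X;W)$ over its $G$-conjugates does not change $\Tr(A\Pi)$. It preserves evenness and replaces the principal symbol $a$ by $\bar a(z)=\int_G\pi(g)^{-1}a(gz)\pi(g)\,dg$.

We recall some consequences of the slice theorem \cite{Bre72}. For $x\in X$ with stabilizer $K=G_x$, decompose the normal space of the orbit as
\[
 (\g x)^\perp=F_x\oplus\cN_x,
\]
where $F_x$ is the subspace of $K$-fixed vectors and $\cN_x$ is its orthogonal complement. We identify a small open ball $\cD\subset(\g x)^\perp$ around $0$ with its image under $\exp_x$. Then $U=G\cD\cong G\times_K\cD$ is an open neighborhood of $Gx$, called a \emph{tube}. The orbit is principal exactly if $\cN_x=0$. The principal orbits form an open dense set $X_{\rm reg}$. They have the same dimension $\kappa$, and their stabilizers are conjugate to one group $H_{\rm prin}$. We put
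\begin{equation}\label{eq:d}
 d=n-\kappa=\dim X/G=\dim F_x+\dim\cN_x/G_x,\qquad m_\chi=[\pi_{\chi|H_{\rm prin}}:1].
\end{equation}

A \emph{stratum} $Y\subset X$ is the preimage of a connected component of the set of orbits of one type. If $x\in Y$, then $Y\cap\cD=F_x\cap\cD$, and this set is a chart for the manifold $Y/G$. The quotient of $\{(x,\xi):x\in Y,\ \xi\in F_x\}$ by $G$ is $T^*(Y/G)$. Let $\nu_Y$ be the invariant measure on this set whose image in $T^*(Y/G)$ is the symplectic volume. We regard it as a measure on $T^*X$, and we write $\nu=\nu_{X_{\rm reg}}$.

\begin{Def}[Walls]
A stratum $Y$ is a \emph{wall} if $\dim Y/G=d-1$. Equivalently, $G_x$ acts transitively on the unit sphere of $\cN_x\ne0$ for $x\in Y$. Let $\mathcal H_l$ be the space of complex harmonic polynomials on $\cN_x$ which are homogeneous of degree $l$. We put
\begin{equation}\label{eq:cY}
 c_Y(W)=-\frac12\sum_{l\ge0}\Big(l+\frac{\dim\cN_x}2-1\Big)\dim(\mathcal H_l\otimes W)^{G_x}.
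\end{equation}
\end{Def}

By Frobenius reciprocity the dimensions in this sum add up to $\dim W^{H_{\rm prin}}$, so the sum is finite. By the slice theorem it does not depend on $x\in Y$.

The zero level of the momentum map is $\Omega_0=\{(x,\xi):\xi\perp\g x\}$. Let $\Reg\Omega_0$ be the set of $z\in\Omega_0$ whose stabilizer is conjugate to $H_{\rm prin}$. The quotient $\Reg\Omega_0/G$ is a symplectic manifold, and the flow of an invariant Hamiltonian preserves $\Reg\Omega_0$ and induces a Hamilton flow on the quotient \cite{SL91}.

The open subset $T^*(X_{\rm reg}/G)$ has full measure in this quotient. Indeed, if $(x,\xi)\in\Reg\Omega_0$, then $\exp_x(t\xi)$ has stabilizer $G_{(x,\xi)}$ for small $t\neq0$. So each trajectory of the volume preserving geodesic flow meets the complement only at isolated times, and Fubini's theorem applies. Thus $\nu$ is the lift of the symplectic volume of $\Reg\Omega_0/G$, and it is preserved by the flow of every invariant Hamiltonian.

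For $X=\R^n$ we have $d\nu=d(\Reg\Omega_0)(z)/\Vol(Gz)$, because the orthogonal complement of $\g z$ in $T_z\Reg\Omega_0$ is a complex subspace of $\R^{2n}=\C^n$. This is the measure used in \cite{Wei14}.

\section{Complete weak Weyl asymptotics}\label{sec:weak}

Our first main result replaces \eqref{eq:Weich} by an expansion to all orders. It makes no assumption on the dynamics.

\begin{thm}\label{thm:weak}
Assume Hypothesis \ref{hyp:H} and let $\chi\in\hat G$. There are distributions $\cL_0,\cL_1,\dots$ on $I$ with the following property. For each compact interval $J\subset I$ and each $N$ there are $C,k,h_0>0$ such that
\begin{equation}\label{eq:weak}
 \Big|\Tr f(\hat H_\chi)-d_\chi\sum_{j<N}(2\pi h)^{j-d}\cL_j(f)\Big|\le Ch^{N-d}\|f\|_{C^k}
\end{equation}
for all $h\le h_0$ and all smooth $f$ supported in $J$. The leading coefficient is $\cL_0(f)=m_\chi\int f(H)\,d\nu$. If $\hat H$ is even, then
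\begin{equation}\label{eq:L1}
 \cL_1(f)=\sum_{Y\ \mathrm{wall}}c_Y(W_\chi)\int f(H)\,d\nu_Y.
\end{equation}
\end{thm}

\begin{rem}
For a reflection in a hyperplane, \eqref{eq:cY} gives $1/4$ for the trivial character and $-1/4$ for the sign character. These are the familiar Neumann and Dirichlet constants. Formula \eqref{eq:L1} can fail if $\hat H$ is not even. For $G=SO(2)$, adding a multiple of the angular momentum to $H$ shifts the spectrum of $\hat H_\chi$ by a multiple of $h$ and leaves $H$ unchanged on $\Omega_0$.
\end{rem}

We deduce the theorem from a statement on all operators in $\Psi(X;W)$. Let $\Pi_z$ be the orthogonal projector of $W$ onto $W^{G_z}$.

\begin{thm}\label{thm:trace}
Let $A\in\Psi(X;W)$.
\begin{enumerate}
\item[(i)] There is an asymptotic expansion $\Tr(A\Pi)\sim\sum_{j\ge0}(2\pi h)^{j-d}\ell_j(A)$.
\item[(ii)] The measure $\nu$ is locally finite on $T^*X$, and $\ell_0(A)=\int\tr(\sigma(A)(z)\Pi_z)\,d\nu(z)$.
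\item[(iii)] If $A$ is even and $\sigma(A)$ is scalar, then $\ell_1(A)=\sum_{Y\ \mathrm{wall}}c_Y(W)\int\sigma(A)\,d\nu_Y$.
\end{enumerate}
\end{thm}

\subsection{Linear actions and lattice sums}

We first show that only integer powers of $h$ occur when $X$ is a vector space. The next lemma is a form of Weyl's integration formula for disconnected groups, compare \cite[Section IV.4]{BtD85}.

\begin{lem}\label{lem:Weyl}
There are finitely many closed abelian subgroups $S_i\subset G$, and finite linear combinations $\delta_i$ of characters of $S_i$, such that $\int_G\phi\,dg=\sum_i\int_{S_i}\phi\,\delta_i\,ds$ for every continuous class function $\phi$.
\end{lem}

\begin{proof}
Let $G_0$ be the identity component and consider one component $G_0g_0$. Let $\T$ be a maximal torus of the centralizer of $g_0$, with Lie algebra $\mathfrak t$. The closed subgroup $S$ generated by $\T$ and $g_0$ is abelian. By maximality its identity component is $\T$. Consider the map
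\[
 q:G_0/\T\times\T g_0\to G_0g_0,\qquad (g\T,s)\mapsto gsg^{-1},
\]
between closed connected manifolds of the same dimension. Fix an invariant scalar product on $\g$. With respect to invariant volume forms, the Jacobian of $q$ is a nonzero constant times
\[
 \delta(s)=\det\big((1-\Ad(s^{-1}))_{|\mathfrak t^\perp}\big)=\prod_\alpha\big(1-\overline{\alpha(s)}\big),
\]
where $\alpha$ runs through the characters of $S$ in $\mathfrak t^\perp\otimes\C$. We have $\delta\ge0$ since $\Ad(s^{-1})$ is orthogonal.

No $\alpha$ equals $1$ on all of $\T g_0$. Otherwise $\mathfrak t^\perp$ would contain a nonzero vector fixed by $S$, which contradicts the maximality of $\T$. By analyticity, $\int_{\T g_0}\delta>0$. The degree formula gives $\deg(q)\int_{G_0g_0}\phi=c\int_{\T g_0}\phi\,\delta$ with $c\ne0$, and the choice $\phi=1$ shows that $\deg(q)\ne0$. Finally, the indicator function of $\T g_0$ in $S$ is a combination of characters of the finite group $S/\T$.
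\end{proof}

The second lemma combines two classical facts, for which see \cite{Sta82} and \cite{GS07,BV15}. We write $\N=\{0,1,\dots\}$ and $\alpha+\frac12=(\alpha_1+\frac12,\dots,\alpha_n+\frac12)$.

\begin{lem}\label{lem:lattice}
Let $\varphi$ be a homomorphism from $\Z^n$ to an abelian group, let $\lambda$ be an element of this group, and put $\mathcal A=\N^n\cap\varphi^{-1}(\lambda)$. For $b\in C_0^\infty(\R^n)$, the sum $\sum_{\alpha\in\mathcal A}b(h(\alpha+\frac12))$ has an asymptotic expansion in integer powers of $h$.
\end{lem}

\begin{proof}
By Dickson's lemma, a subset of $\N^n$ has only finitely many minimal elements for the componentwise order. Let $v_1,\dots,v_r$ be those of $(\N^n\cap\ker\varphi)\setminus\{0\}$. Every $\alpha\in\mathcal A$ is the sum of a minimal element of $\mathcal A$ and an element of $\sum_i\N v_i$. So the monomials $t^\alpha$, $\alpha\in\mathcal A$, span a finitely generated $\N^n$-graded module over $\C[y_1,\dots,y_r]$, where $y_i$ acts as $t^{v_i}$. Hilbert's syzygy theorem gives
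\[
 \sum_{\alpha\in\mathcal A}t^\alpha=\frac{\sum_\beta p_\beta t^\beta}{\prod_i(1-t^{v_i})}
\]
with a polynomial numerator. Comparing coefficients, we find that our sum equals
\[
 \sum_\beta p_\beta\sum_{k\in\N^r}\psi_\beta(h,hk),\qquad \psi_\beta(h,s)=b\Big(h(\beta+\tfrac12)+\sum_is_iv_i\Big).
\]
Since $v_i\in\N^n\setminus\{0\}$, the smooth function $\psi_\beta$ has compact support in $[0,1]\times[0,\infty[^r$. Apply Taylor's formula in its first argument. In each of the other arguments apply the Euler-Maclaurin formula
\begin{equation}\label{eq:EM}
 \sum_{k\ge0}\psi(hk)\sim\frac1h\int_0^\infty\psi(s)\,ds+\frac12\psi(0)-\sum_{j\ge1}\frac{B_{2j}}{(2j)!}h^{2j-1}\psi^{(2j-1)}(0),
\end{equation}
whose remainders are uniform on bounded sets of test functions.
\end{proof}

For a Euclidean space $V$ we identify $T^*V$ with $V\otimes\C$ by $z=x+i\xi$.

\begin{prop}\label{prop:linear}
Let $X=V$ be a vector space. There are distributions $\tau_j^V$, $j\ge-n$, such that
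\[
 \Tr(\Op_h^w(a)\Pi)\sim\sum_{j\ge-n}(2\pi h)^j\tau_j^V(a),\qquad a\in C_0^\infty(T^*V;\End W).
\]
The distribution $\tau=\tau_j^V$ satisfies
\begin{equation}\label{eq:homog}
 \tau\big(a(re^{i\theta}\,\cdot\,)\big)=r^{2j}\tau(a),\qquad r>0,\ \theta\in\R.
\end{equation}
\end{prop}

\begin{proof}
For $u\in U(n)$ there is a unitary operator $\Gamma(u)$, unique up to a phase, with
\[
 \Gamma(u)\Op_h^w(a)\Gamma(u)^{-1}=\Op_h^w(a\circ u^{-1}).
\]
This is the metaplectic covariance of the Weyl quantization \cite[Chapter 4]{Fol89}. As $\Gamma(u)$ commutes with the harmonic oscillator, we can normalize it to fix the ground state. Then $\Gamma$ is a representation of $U(n)$ which extends the representation $M$ of $O(n)$. A diagonal matrix $u$ multiplies the Hermite function $e_\alpha$ by $u_{11}^{\alpha_1}\cdots u_{nn}^{\alpha_n}$. The $e_\alpha$ are joint eigenfunctions of the Weyl quantizations $\hat I_k$ of $I_k=\frac12(x_k^2+\xi_k^2)$, with eigenvalues $h(\alpha_k+\frac12)$.

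We may replace $a$ by $\bar a$. Then $\Tr(\Op_h^w(a)(M(g)\otimes\pi(g)))$ is a continuous class function of $g$. Apply Lemma \ref{lem:Weyl} and diagonalize $\pi$ on each $S_i$. This writes $\Tr(\Op_h^w(a)\Pi)$ as a finite linear combination, with coefficients independent of $h$, of integrals
\[
 \int_S\overline{\lambda(s)}\Tr\big(\Op_h^w(c)M(s)\big)\,ds.
\]
Here $S$ is a compact abelian group, $\lambda\in\hat S$, and $c$ is a scalar symbol. Choose $u\in U(n)$ which diagonalizes the action of $S$ on $\C^n$. Then $S$ acts on $\Gamma(u)^{-1}e_\alpha$ by a character $\varphi(\alpha)$, where $\varphi:\Z^n\to\hat S$ is a homomorphism. The integral therefore equals
\begin{equation}\label{eq:diag}
 \sum_{\alpha\in\mathcal A}\langle Be_\alpha,e_\alpha\rangle,\qquad \mathcal A=\N^n\cap\varphi^{-1}(\lambda),
\end{equation}
with $B=\Op_h^w(c\circ u^{-1})$.

We claim that \eqref{eq:diag} has an expansion in integer powers of $h$ for every $B\in\Psi(V)$. The sum does not change if $B$ is averaged over the diagonal torus of $U(n)$. After averaging, $\sigma(B)=b(I_1,\dots,I_n)$ with $b\in C_0^\infty(\R^n)$, because a smooth invariant is a smooth function of the generating polynomial invariants \cite{Sch75}. By the joint functional calculus (\cite{Cha88}, \cite[Chapter 8]{DS99}), the operator $b(\hat I_1,\dots,\hat I_n)$ lies in $\Psi(V)$ and has the same principal symbol. Thus \eqref{eq:diag} equals
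\[
 \sum_{\alpha\in\mathcal A}b(h(\alpha+\tfrac12))+h\sum_{\alpha\in\mathcal A}\langle B_1e_\alpha,e_\alpha\rangle,\qquad B_1\in\Psi(V).
\]
After $N$ repetitions the last term is $\cO(h^{N-n})$, and Lemma \ref{lem:lattice} proves the claim.

The resulting expansion has no terms with $j<-n$, since the trace is $\cO(h^{-n})$. Its coefficients are, successively, pointwise limits of distributions, and hence distributions. Rotation invariance holds because $\Gamma(e^{i\theta})$ commutes with $\Pi$. Finally, a unitary dilation of $L^2(V)$ conjugates $\Op_h^w(a(r\,\cdot))$ to $\Op_{r^2h}^w(a)$ and commutes with $\Pi$. This gives \eqref{eq:homog}.
\end{proof}

In the rest of this section a \emph{measure} is a distribution of order zero, and \emph{mass} refers to its total variation.

\begin{lem}\label{lem:homog}
Let $V\ne0$ and let $\tau$ be a distribution on $T^*V$ which satisfies \eqref{eq:homog}.
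\begin{enumerate}
\item[(a)] Suppose that $\tau$ vanishes on $\{x\ne0\}$. If $j<0$, then $\tau=0$. If $j=0$, then $\tau(a)$ depends only on $a(0)$.
\item[(b)] Suppose that $\tau$ is a measure on $\{x\ne0\}$ and that $j<0$. Then $\tau$ is a measure on $T^*V$ with no mass on $\{x=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the rotation $z\mapsto iz$, both assumptions extend from $\{x\ne0\}$ to $\{z\ne0\}$. In case (a), $\tau(a)$ is therefore a finite combination of derivatives of $a$ at $0$. A derivative of order $k$ scales with $r^k$, so only $k=2j$ can occur.

In case (b), the mass of the shell $\{2^{-k-1}<|z|\le2^{-k}\}$ is a constant times $2^{2jk}$. This is summable over $k\ge0$. So the restriction of $\tau$ to $\{z\ne0\}$ extends to a measure $\tau'$ with no mass at $0$. It satisfies \eqref{eq:homog}, and (a) gives $\tau=\tau'$. The sets $e^{i\theta}\{x=0,\ 0<|\xi|\le R\}$, $0\le\theta<\pi$, are disjoint, have equal mass and lie in one ball. Their mass must be zero.
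\end{proof}

\subsection{Reduction to a slice}

Fix $x\in X$ and put $K=G_x$, $F=F_x$, $\cN=\cN_x$. Let $U=G\cD$ be a tube and $\mathfrak m$ a $K$-invariant complement of the Lie algebra of $K$ in $\g$. The map $(y,v)\mapsto e^yv$, for small $y\in\mathfrak m$ and $v\in\cD$, defines coordinates near $\cD$. Let $(\eta,\xi)$ be the dual coordinates, and let $\iota:T^*\cD\to T^*X$ be the embedding given by $y=0$, $\eta=0$. For a symbol $a$ with compact support in $T^*U$ we extend $\bar a\circ\iota$ by zero and set
\[
 (\cR a)(z')=\int_{T^*F}\bar a\big(\iota(z'',z')\big)\,dz'',\qquad z'\in T^*\cN.
\]
If $Y$ is the stratum of $x$, then the restriction of $\iota$ to $T^*(F\cap\cD)$ induces a canonical chart of $T^*(Y/G)$. For scalar $a$ this gives
\begin{equation}\label{eq:R0}
 (\cR a)(0)=\int a\,d\nu_Y.
\end{equation}

\begin{lem}\label{lem:slice}
Let $A\in\Psi(X;W)$ with $\WF(A)\subset T^*U$. There is $A'\in\Psi(\cN;W)$ with $\sigma(A')=\cR\sigma(A)$ and
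\[
 \Tr(A\Pi_G)=(2\pi h)^{-\dim F}\Tr(A'\Pi_K)+\cO(h^\infty).
\]
If $A$ is even, so is $A'$.
\end{lem}

For $\cN=0$, an element of $\Psi(\cN;W)$ is simply an endomorphism of $W$ with an asymptotic expansion in $h$.

\begin{proof}
We discard the negligible part of $A$, multiply on both sides by an invariant cut-off function, and average over $G$. After this $A$ commutes with $G$, and its kernel has compact support in $U\times U$. Off the diagonal the kernel is $\cO(h^\infty)$ with all derivatives.

For a smooth positive $K$-invariant function $\varrho$ we have $\int_U\phi=\int_\cD\int_G\phi(gv)\,dg\,\varrho(v)\,dv$. An invariant element $u$ of $L^2(U;W)$ satisfies $u(gv)=\pi(g)u(v)$. Hence $u\mapsto\varrho^{1/2}u_{|\cD}$ is a unitary map from $L^2(U;W)^G$ onto $L^2(\cD;W)^K$.

We compute $(Au)_{|\cD}$ in terms of $u_{|\cD}$. Let $\theta(y)$ be a cut-off function equal to $1$ near $y=0$. Replacing $u$ by $\theta u$ changes the result by an operator applied to $u_{|\cD}$ whose kernel is compactly supported and $\cO(h^\infty)$ in $C^\infty$. Let $a$ be the full symbol of $A$ in the coordinates $(y,v)$. Since $u(e^yv)=\pi(e^y)u(v)$, we obtain $(Au)_{|\cD}=\Op_h(b)(u_{|\cD})$ up to such an error, with
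\begin{align*}
 b(v,\xi)&=(2\pi h)^{-\dim\mathfrak m}\iint e^{-iy\eta/h}a(0,v,\eta,\xi)\,\theta(y)\pi(e^y)\,dy\,d\eta\\
 &\sim\sum_\gamma\frac{(-ih)^{|\gamma|}}{\gamma!}\,\partial_\eta^\gamma a(0,v,0,\xi)\,\partial_y^\gamma\pi(e^y)_{|y=0}.
\end{align*}
The leading term is $\sigma(A)\circ\iota$, and $b$ is even if $a$ is. Conjugating by $\varrho^{1/2}$, we get $B\in\Psi(F\oplus\cN;W)$ with the same two properties and with $\Tr(A\Pi_G)=\Tr(B\Pi_K)+\cO(h^\infty)$.

The group $K$ acts trivially on $F$, so we can take the partial trace over $L^2(F)$. This integrates the Weyl symbol of $B$ over $T^*F$ and multiplies it by $(2\pi h)^{-\dim F}$.
\end{proof}

\subsection{Proof of the expansion}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
In Lemma \ref{lem:slice} we write $d'=\dim\cN/K$, so that $d=\dim F+d'$ by \eqref{eq:d}. If $X=V$ is a vector space and $x\ne0$, then $x\in F_x$, and thus $\dim\cN_x<\dim V$. This allows induction on $\dim V$, for all groups and all $W$ at once.

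\emph{Step 1: The order for linear actions.} We claim that $\tau_j^V=0$ for $j<-d$, that $\tau_{-d}^V$ is a measure, and that this measure has no mass on $\{x=0\}$ if $V\ne0$.

For $V=0$ this is clear. Let $V\ne0$, and let $a$ be supported over a tube around a nonzero orbit. Lemma \ref{lem:slice} and the induction hypothesis give
\[
 \Tr(\Op_h^w(a)\Pi)=(2\pi h)^{-d}\tau^{\cN}_{-d'}(\cR a)+\cO(h^{1-d}).
\]
So on $\{x\ne0\}$ the distributions $\tau_j^V$ with $j<-d$ vanish, and $\tau_{-d}^V$ is a measure. Since $d\ge1$, Lemma \ref{lem:homog} proves the claim.

\emph{Step 2: Proof of (i) and (ii).} By an invariant partition of unity we may assume that $\WF(A)$ lies over a tube. Lemma \ref{lem:slice}, Proposition \ref{prop:linear} and Step 1 then give (i), with
\begin{equation}\label{eq:l0}
 \ell_0(A)=\tau^{\cN}_{-d'}(\cR\sigma(A)).
\end{equation}
Thus $\ell_0$ is a measure on $T^*X$ applied to $\sigma(A)$. As an identity between measures, \eqref{eq:l0} extends to bounded Borel symbols $a$ with compact support in $T^*U$.

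Let $Y$ be the stratum of the central orbit of $U$. If $a$ vanishes outside $T^*X_{|Y}$, then $\cR a$ vanishes outside the fiber $T_0^*\cN$. For $\cN\ne0$, Step 1 now shows that $\ell_0$ has no mass over $Y\cap U$. Countably many such sets cover $X\setminus X_{\rm reg}$. For $\cN=0$, the right hand side of \eqref{eq:l0} is
\[
 \int_{T^*F}\tr\big(\bar a(\iota(z))\Pi_{\iota(z)}\big)\,dz=\int\tr(a(z)\Pi_z)\,d\nu(z).
\]
This proves the formula in (ii). The case of the trivial representation $W=\C$ shows that $\nu$ is locally finite.

\emph{Step 3: The second coefficient for linear actions.} For a scalar symbol $a$ on $T^*V$ put
\[
 \beta^V(a)=\tau^V_{1-d}(a^{\rm ev}),\qquad a^{\rm ev}(x,\xi)=\tfrac12\big(a(x,\xi)+a(x,-\xi)\big).
\]
Complex conjugation of $z$ normalizes the rotations, so $\beta^V$ satisfies \eqref{eq:homog} with $j=1-d$.

Let $A$ be as in (iii), on any $X$, with wave front set over a tube. In the Weyl symbol $a_0'+ha_1'+\dots$ of $A'$, the term $a_0'$ is scalar and even in $\xi$, while $a_1'$ is odd. Both $\nu$ and $\Pi_z$ are invariant under $\xi\mapsto-\xi$. So (ii), applied to $\cN$, gives $\tau^{\cN}_{-d'}(a_1')=0$. Consequently
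\begin{equation}\label{eq:l1}
 \ell_1(A)=\beta^{\cN}(\cR\sigma(A)).
\end{equation}

We claim that $\beta^V$ is always a measure. More precisely, it is zero if $d=0$, it is a multiple of $\delta_0$ if $d=1$, and it has no mass on $\{x=0\}$ if $d\ge2$. If $d=0$, then $V=0$ and the claim is clear. In the other cases we apply \eqref{eq:l1} to $A=\Op_h^w(a^{\rm ev})$ near the nonzero orbits. If $d=1$, then $\cN_x=0$ for all $x\ne0$ by \eqref{eq:d}. So $\beta^V$ vanishes on $\{x\ne0\}$, and Lemma \ref{lem:homog}(a) applies. If $d\ge2$, then $\beta^V$ is a measure on $\{x\ne0\}$ by induction, and Lemma \ref{lem:homog}(b) applies.

\emph{Step 4: Proof of (iii).} Let $x$ lie on a wall $Y$, so that $\beta^{\cN}=c\,\delta_0$. We determine $c$ from the harmonic oscillator $\hat I=\Op_h^w(|z|^2/2)$ on $\cN$. On $L^2(\cN;W)^K$, each pair $(k,l)\in\N^2$ contributes the eigenvalue $h(2k+s_l)$ with multiplicity $\dim(\mathcal H_l\otimes W)^K$, where $s_l=l+\frac12\dim\cN$. For $f\in C_0^\infty(\R)$, formula \eqref{eq:EM} gives
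\[
 \sum_{k\ge0}f(h(2k+s_l))=\frac1{2h}\int_0^\infty f(s)\,ds-\frac{s_l-1}2f(0)+\cO(h).
\]
On the other hand, $f(\hat I)$ has the Weyl symbol $f(|z|^2/2)+\cO(h^2)$. The constant term of $\Tr(f(\hat I)\Pi_K)$ is therefore $cf(0)$. Comparison with \eqref{eq:cY} gives $c=c_Y(W)$.

By \eqref{eq:l1} and Step 3, on the operators in (iii) $\ell_1$ is given by a measure on $T^*X$ which is invariant under $\xi\mapsto-\xi$. As in Step 2, its restriction to $T^*X_{|Y\cap U}$ is computed from the restriction of $\beta^{\cN}$ to $T_0^*\cN$. This restriction is zero unless $Y$ is a wall. For a wall we obtain $c_Y(W)\nu_Y$ by \eqref{eq:R0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Apply Theorem \ref{thm:trace} with $W=W_\chi$ to $f(\hat H)\otimes1$ and use \eqref{eq:PchiPi}. This gives the expansion for each fixed $f$, together with the formulae for $\cL_0$ and $\cL_1$. As in Proposition \ref{prop:linear}, the $\cL_j$ are distributions. Fix $h_0$ such that $\hat H$ has at most $Ch^{-n}$ eigenvalues in $J$ for all $h\le h_0$. The remainders in \eqref{eq:weak}, multiplied by $h^{d-N}$, then form a pointwise bounded family of continuous functionals on the Fréchet space of smooth functions supported in $J$. The Banach-Steinhaus theorem gives the uniform bound.
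\end{proof}

\begin{cor}\label{cor:heat}
Let $X$ be closed and $L=-\Delta+\cV_1$ with $\cV_1$ smooth, real and invariant. As $t\to0^+$,
\[
 \Tr(e^{-tL}P_\chi)\sim d_\chi\sum_{j\ge0}(4\pi t)^{(j-d)/2}a_j,
\]
with $a_0=m_\chi\Vol(X_{\rm reg}/G)$ and $a_1=\sum_{Y\ \mathrm{wall}}c_Y(W_\chi)\Vol(Y/G)$. The volumes refer to the quotient metric.
\end{cor}

\begin{proof}
Choose $\psi_0\in C_0^\infty(\R)$ and $\psi\in C_0^\infty(]0,\infty[)$ with $\psi_0(\lambda)+\sum_{k\ge1}\psi(4^{-k}\lambda)=1$ for $\lambda\ge-1$. Put $f_0(\lambda)=e^{-\lambda}\psi_0(\lambda)$ and $f_k(\lambda)=e^{-4^k\lambda}\psi(\lambda)$ for $k\ge1$. With $h_k=2^{-k}\sqrt t$ we have $e^{-tL}=\sum_kf_k(h_k^2L)$ for small $t$. The $f_k$ are supported in one compact interval, and each of their $C^l$-norms decreases faster than any power of $2^{-k}$. So we can sum \eqref{eq:weak} for $\hat H=h^2L$, $h=h_k$ and $f=f_k$ over $k$. The first two terms are obtained by integrating $e^{-|\xi|^2}$ against the measures $\nu$ and $\nu_Y$, which are homogeneous in $\xi$.
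\end{proof}

\begin{rem}
This proves the first assertion of \cite[Conjecture 2.5]{Ric10}. By \cite[Corollary 2.2]{Ric10}, it also removes the logarithms from the basic heat trace of the Riemannian foliations considered there. Indeed, the weighted Laplacian occurring in that corollary is conjugate, by a positive invariant function, to an operator $L$ as above.

The second assertion of the conjecture says that $a_j=0$ for odd $j$ if $\chi$ is trivial and the action preserves an orientation. It does not hold as stated. The rotation action of $SO(3)$ on $S^3$ has two walls with $c_Y=-1/4$, in agreement with the invariant heat trace $e^t\sum_{k\ge1}e^{-tk^2}=\frac12e^t(\sqrt{\pi/t}-1)+\cO(t^\infty)$.
\end{rem}

\section{Equivariant Gutzwiller formula at the period zero}\label{sec:zero}

We now study the spectrum on the scale $h$, and we assume Hypothesis \ref{hyp:H} from here on. For $0\le\zeta\in C_0^\infty(I)$, $f\in\mathcal S(\R)$, and $A\in\Psi(X)$ or $A=1$, put
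\begin{equation}\label{eq:rho}
 \rho^{\chi,A}_{E,h}(f)=\Tr\Big(A\zeta(\hat H)f\Big(\frac{E-\hat H}h\Big)P_\chi\Big)=\frac1{2\pi}\int\hat f(t)e^{iEt/h}\Tr\big(A\zeta(\hat H)e^{-it\hat H/h}P_\chi\big)\,dt,
\end{equation}
where $\hat f(t)=\int e^{-i\lambda t}f(\lambda)\,d\lambda$. For $A=1$ this is the spectral distribution $\rho^\chi_{E,h}$, which is expanded in \cite{Wei14} when $0\notin\supp\hat f$. In Section \ref{sec:ns} we derive a decay estimate for the integrand from the $G$-non-stationary condition. In Section \ref{sec:proofzero} we combine it with Section \ref{sec:weak} to treat $t=0$. Section \ref{sec:long} deals with longer times.

\subsection{The $G$-non-stationary condition and a decay estimate}\label{sec:ns}

The following is condition (H2$'$) of \cite{Wei14}.

\begin{Def}
An energy $E\in I$ is \emph{$G$-non-stationary} if $X_H(z)\notin\g z$ for all $z\in\Omega_0\cap\Sigma_E$. We denote the set of these energies by $I_0$.
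\end{Def}

\begin{rem}\label{rem:ns}
If $z\in\Omega_0$ and $X_H(z)\in\g z$, then $dH(z)$ is the differential of a component of the momentum map. So $z$ is a critical point of $H$ on every submanifold of $T^*X$ which passes through $z$ and lies in $\Omega_0$. Countably many such submanifolds cover $\Omega_0$, and by Sard's theorem $I\setminus I_0$ has measure zero.

The canonical one-form $\xi\,dx$ vanishes on $\g z$ for $z\in\Omega_0$. In Example \ref{ex:ell} its value on $X_H$ is $mp$, so $I_0=\,]0,\infty[$. In Example \ref{ex:Schr} its value is $2|\xi|^2$. At $\xi=0$ the vector $X_H=(0,-d\cV)$ is vertical, whereas $\g z$ is tangent to the zero section. So in this case $I_0$ is the set of regular values of $\cV$.
\end{rem}

\begin{lem}\label{lem:box}
Let $z\in H^{-1}(I)$ with $X_H(z)\notin\g z$. There is a real invariant $q\in C_0^\infty(T^*X)$ with $X_Hq=1$ near $Gz$. Let furthermore $\hat H_1\in\Psi(X)$ commute with $G$ and have principal symbol $H$ near $Gz$. Then there is $Q\in\Psi(X)$, commuting with $G$, such that $\frac ih[\hat H_1,Q]$ has full symbol $1$ near $Gz$.
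\end{lem}

\begin{proof}
Fix an invariant metric on $T^*X$. The vector $X_H(z)$ is fixed by $G_z$, and so is its component $v\ne0$ normal to $Gz$. Hence $q_0(g\exp_zw)=\langle w,v\rangle$, for small normal vectors $w$, defines an invariant function near $Gz$. On $Gz$ we have $q_0=0$ and $X_Hq_0>0$.

Let $Z_0$ be a small invariant neighborhood of $Gz$ in the hypersurface $\{q_0=0\}$. For small $\varepsilon$, the map $(t,w)\mapsto\Phi_t(w)$ is a diffeomorphism from $]-\varepsilon,\varepsilon[\,\times Z_0$ onto an invariant open set. It is injective because $q_0$ increases along the trajectories. The coordinate $t$ of this flow box, multiplied by an invariant cut-off function, is the required $q$.

Choose smaller flow boxes $O_0\Supset O_1\Supset\cdots$ which all contain one neighborhood of $Gz$, with $X_Hq=1$ on $O_0$. Let $Q_0$ have principal symbol $q$. Suppose that the full symbol of $\frac ih[\hat H_1,\sum_{j\le k}h^jQ_j]$ is $1+h^{k+1}r+\cO(h^{k+2})$ on $O_k$. Solve $X_Hu=-r$ on $O_k$ by integration in $t$, and choose $Q_{k+1}$ with wave front set in $O_k$ and principal symbol $u$ on $O_{k+1}$. This continues the induction. Finally take an asymptotic sum of the $h^jQ_j$ and average it over $G$.
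\end{proof}

An invariant function is annihilated by $\g z$. The lemma therefore shows that $X_H(z)\notin\g z$ is an open condition, and so $I_0$ is open.

Near $Gz$, the Hamilton flow of $-q$ increases $H$ at unit speed. It also preserves $\Reg\Omega_0$ and $\nu$. In particular, each $E\in I_0$ is a regular value of $H$ on $\Reg\Omega_0$, and $d\nu=d\nu_E\,dE$ defines the Liouville measure $\nu_E$ on $\Reg\Omega_0\cap\Sigma_E$. Near any point of $\Omega_0\cap\Sigma_E$, regular or not, this flow carries $\nu_E$ to $\nu_{E+s}$ in time $s$. Since $\nu$ is locally finite, it follows that $\nu_E$ is finite and that $\int a\,d\nu_E$ is continuous in $E\in I_0$ for every continuous $a$.

For $\zeta$ as above, choose a real $\phi\in C_0^\infty(I)$ with $\phi(\lambda)=\lambda$ near $\supp\zeta$. Put $\hat H_1=\phi(\hat H)\in\Psi(X)$ and $U(t)=e^{-it\hat H_1/h}$. In \eqref{eq:rho} we may replace $e^{-it\hat H/h}$ by $U(t)$. By Egorov's theorem \cite[Chapters 11 and 15]{Zw12}, conjugation with $U(t)$ preserves $\Psi(X)$ and moves wave front sets by the flow of $\phi\circ H$, uniformly for bounded $t$. Near $H^{-1}(\supp\zeta)$ this flow is $\Phi_t$.

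\begin{lem}\label{lem:off}
If $B\in\Psi(X)$ and $\WF(B)\cap\Omega_0=\emptyset$, then $BP_\chi$ is negligible.
\end{lem}

\begin{proof}
After a microlocal partition of unity there is $y\in\g$ such that the differential operator $L=\frac hi\frac d{dt}M(e^{ty})_{|t=0}$ is elliptic on $\WF(B)$. For each $k$ we then have $B\equiv B_kL^k$ with some $B_k\in\Psi(X)$. As $L^2_\chi(X)$ is a sum of copies of one finite dimensional representation, $\|L^kP_\chi\|=\cO(h^k)$. So $BP_\chi$ has trace norm $\cO(h^{k-n})$.
\end{proof}

\begin{prop}\label{prop:decay}
Let $\supp\zeta\subset I_0$. There is $T_0>0$, independent of $A$, such that for every $k$
\[
 \big|\Tr\big(A\zeta(\hat H)U(t)P_\chi\big)\big|\le C_kh^{-n}\langle t/h\rangle^{-k},\qquad |t|\le T_0.
\]
\end{prop}

\begin{proof}
The set $H^{-1}(\supp\zeta)$ is compact. So it suffices to find, for each of its points $z$, a neighborhood $O$ and a time $T_z>0$ such that the bound holds for $\Tr(BU(t)P_\chi)$ whenever $\WF(B)\subset O$ and $|t|\le T_z$. For $z\notin\Omega_0$ this follows from Lemma \ref{lem:off}, since $P_\chi$ commutes with $U(t)$.

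For $z\in\Omega_0$ take $Q$ from Lemma \ref{lem:box}. Choose $O$ and $T_z$ such that $\frac ih[\hat H_1,Q]$ has full symbol $1$ on $\Phi_s(O)$ for $|s|\le T_z$. We have
\[
 [Q,U(t)]=\int_0^tU(s)\,\tfrac ih[\hat H_1,Q]\,U(-s)\,ds\ U(t),
\]
and Egorov's theorem gives $B[Q,U(t)]\equiv tBU(t)$, uniformly for $|t|\le T_z$. Since $Q$ commutes with $P_\chi$, cyclicity of the trace yields
\[
 \frac th\Tr(BU(t)P_\chi)=\Tr(B_1U(t)P_\chi)+\cO(h^\infty),\qquad B_1=h^{-1}[B,Q]\in\Psi(X).
\]
As $\WF(B_1)\subset O$, we can repeat the argument. This gives $(t/h)^k\Tr(BU(t)P_\chi)=\cO(h^{-n})$ for all $k\ge0$.
\end{proof}

\subsection{Proof of the expansion at the period zero}\label{sec:proofzero}

The factor $h^{-n}$ in Proposition \ref{prop:decay} is larger than the true order $h^{-d}$. The next lemma shows that this loss is harmless once the weak expansion is known to all orders.

\begin{lem}\label{lem:interp}
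Let $u_h$, $0<h\le h_0$, and $v_0,v_1,\dots$ be continuous functions on $\R$, and put $r_N=u_h-\sum_{j<N}h^jv_j$. Suppose that for all $N$ and $k$
\begin{align}
 |r_N(s)|&\le C_Nh^N\langle s\rangle^{k_N}&&\text{for }s\in\R,\label{eq:i1}\\
 |u_h(s)|&\le C_kh^{-n}\langle s\rangle^{-k}&&\text{for }|s|\le T_0/h,\label{eq:i2}
\end{align}
with some exponents $k_N\ge0$. Then all $v_j$ decrease rapidly, and $|r_N(s)|\le C_{N,k}h^N\langle s\rangle^{-k}$ for $|s|\le T_0/h$ and all $N,k$.
\end{lem}

\begin{proof}
Assume that $v_0,\dots,v_{N-1}$ decrease rapidly. Then $r_N$ satisfies \eqref{eq:i2}. From $v_N=h^{-N}(r_N-r_{N+1})$ we get
\[
 |v_N(s)|\le C_kh^{-n-N}\langle s\rangle^{-k}+Ch\langle s\rangle^{k_{N+1}},\qquad |s|\le T_0/h.
\]
For $l\ge2$ and large $|s|$ we may take $h=|s|^{-l}$ and $k=l(n+N+1)$. This gives $v_N(s)=\cO(|s|^{k_{N+1}-l})$. By induction all $v_j$ decrease rapidly, and all $r_N$ satisfy \eqref{eq:i2}.

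Now put $N'=2N+n$. The geometric mean of the bounds \eqref{eq:i1} and \eqref{eq:i2} for $r_{N'}$ gives $|r_{N'}(s)|\le C_{N,k}h^N\langle s\rangle^{-k}$ for every $k$. The difference $r_N-r_{N'}=\sum_{N\le j<N'}h^jv_j$ satisfies the same bound.
\end{proof}

For $W=W_\chi$ put $\cL_j^A(f)=\ell_j(Af(\hat H)\otimes1)$, so that $\cL_j^1=\cL_j$. We arrive at our second main result.

\begin{thm}\label{thm:zero}
On $I_0$ the distributions $\cL_j^A$ have smooth densities $w_j^A$, and $w_0^A(E)=m_\chi\int\sigma(A)\,d\nu_E$. Let $\supp\zeta\subset I_0$, let $T_0$ be as in Proposition \ref{prop:decay}, and let $f\in\mathcal S(\R)$ with $\supp\hat f\subset[-T_0,T_0]$. Then, uniformly in $E\in\R$,
\begin{equation}\label{eq:zero}
 \rho^{\chi,A}_{E,h}(f)\sim\frac{d_\chi}{2\pi}\sum_{j,k\ge0}(2\pi h)^{1-d+j}\,\frac{(-ih)^k}{k!}\,\hat f^{(k)}(0)\,(\zeta w_j^A)^{(k)}(E).
\end{equation}
\end{thm}

\begin{proof}
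Put
\[
 u_h(s)=d_\chi^{-1}(2\pi h)^d\Tr\big(A\zeta(\hat H)e^{-is\hat H}P_\chi\big),
\]
and let $v_j$ be the Fourier transform of the compactly supported distribution $(2\pi)^j\zeta\cL_j^A$. The proof of \eqref{eq:weak} applies equally with the factor $A$. For the test functions $\zeta(\lambda)e^{-is\lambda}$ it gives \eqref{eq:i1}. Proposition \ref{prop:decay} with $t=hs$ gives \eqref{eq:i2}. By Lemma \ref{lem:interp} the $v_j$ decrease rapidly, so $\zeta\cL_j^A$ is smooth. As $\zeta$ is arbitrary, $\cL_j^A$ is smooth on $I_0$. By Theorem \ref{thm:trace}(ii) the formula for $w_0^A(E)$ holds for almost every $E\in I_0$, and both sides are continuous.

Substituting $t=hs$ in \eqref{eq:rho} gives
\[
 \rho^{\chi,A}_{E,h}(f)=d_\chi(2\pi h)^{-d}\,\frac h{2\pi}\int\hat f(hs)e^{iEs}u_h(s)\,ds.
\]
The integrand is supported in $|s|\le T_0/h$. By Lemma \ref{lem:interp}, replacing $u_h$ by $\sum_{j<N}h^jv_j$ changes the integral by $\cO(h^N)$. Taylor expansion of $\hat f(hs)$ and Fourier inversion now yield \eqref{eq:zero}.
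\end{proof}

We write $w_j=w_j^1$ from now on.

\begin{rem}
In the setting of Example \ref{ex:Weich}, let $E\in I_0$ and suppose that the relative periodic orbits in $\Omega_0\cap\Sigma_E$ are $G$-non-degenerate in the sense of \cite{Wei14}. Changing $\zeta$ away from $E$ changes $\rho^\chi_{E,h}(f)$ only by $\cO(h^\infty)$. Splitting $\hat f$ by a cut-off function, we therefore obtain a complete expansion of $\rho^\chi_{E,h}(f)$ for every $\hat f\in C_0^\infty(\R)$. It is the sum of \eqref{eq:zero} and the orbit terms of \cite[Theorem 4.11]{Wei14}.
\end{rem}

\subsection{Longer times}\label{sec:long}

A point $z$ is \emph{relative periodic} if $\Phi_t(z)\in Gz$ for some $t\ne0$. The equivariant form of the condition of \cite{DG75,Ivr80,PR85} involves only the regular part of $\Omega_0$.

\begin{Def}
An energy $E\in I_0$ is \emph{$G$-aperiodic} if the relative periodic points have $\nu_E$-measure zero.
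\end{Def}

Fix an even $\gamma\in\mathcal S(\R)$ with $\gamma\ge0$, $\int\gamma=1$ and $\supp\hat\gamma\subset[-1,1]$. We will use the following elementary fact. If $f$ is bounded and rapidly decreasing and $T>0$, then there is $\tilde f\in\mathcal S(\R)$ with $\tilde f\ge|f|$ whose Fourier transform is supported in $[-T,T]$. Indeed, one can take a large multiple of the convolution of $\sup_{|y|\le1}|f(\cdot+y)|$ with $\gamma(T\,\cdot)$.

\begin{prop}\label{prop:long}
Let $\supp\zeta\subset I_0$ and let $E$ be $G$-aperiodic. For every $f$ with $\hat f\in C_0^\infty(\R)$,
\[
 \rho^\chi_{E,h}(f)=\frac{d_\chi}{2\pi}(2\pi h)^{1-d}\hat f(0)\zeta(E)w_0(E)+o(h^{1-d}).
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:zero} we may assume that $0\notin\supp\hat f$. The set
\[
 Z=\{z\in\Omega_0\cap H^{-1}(I):\ \Phi_t(z)\in Gz\text{ for some }t\in\supp\hat f\}
\]
is closed in $H^{-1}(I)$. So $Z\cap\Sigma_E$ is compact, and it is a null set for the finite measure $\nu_E$. Given $\varepsilon>0$, choose $A\in\Psi(X)$ with full symbol $1$ near $Z\cap\Sigma_E$ and with $\int|\sigma(A)|^2d\nu_E<\varepsilon$.

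Let $\tilde f\ge|f|$ have Fourier support in $[-T_0,T_0]$. Computing the traces with orthonormal eigenfunctions of $\hat H_\chi$ and using Theorem \ref{thm:zero}, we get
\[
 |\rho^{\chi,A^*A}_{E,h}(f)|\le\rho^{\chi,A^*A}_{E,h}(\tilde f)\le C\varepsilon h^{1-d}+C_\varepsilon h^{2-d},
\]
with $C$ independent of $\varepsilon$. It remains to show that $1-A^*A$ contributes $\cO(h^\infty)$.

Up to such an error we may replace $\zeta$ by a function $\zeta'$ which equals $\zeta$ near $E$ and is supported as close to $E$ as we like. By compactness we can thus arrange that $B=(1-A^*A)\zeta'(\hat H)$ satisfies $\WF(B)\cap Z=\emptyset$. Decompose $B$ by a fine microlocal partition of unity. The pieces with wave front set disjoint from $\Omega_0$ are covered by Lemma \ref{lem:off}. Each other piece $B'$ has its wave front set in an open set $O$ with $g\Phi_t(O)\cap O=\emptyset$ for all $g\in G$ and $t\in\supp\hat f$. Choose $B''\in\Psi(X)$ with $\WF(B'')\subset O$ and $B''B'\equiv B'$. By cyclicity and Egorov's theorem,
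\[
 \Tr(B'U(t)M(g))=\Tr(B'U(t)M(g)B'')+\cO(h^\infty)=\cO(h^\infty),
\]
uniformly in $g$ and $t\in\supp\hat f$. Integration over $g$ and $t$ finishes the proof.
\end{proof}

\section{Strong equivariant Weyl asymptotics}\label{sec:strong}

Let $N_\chi([a,b];h)$ be the number of eigenvalues of $\hat H_\chi$ in $[a,b]$, counted with multiplicity. Since $\cL_1$ is smooth on $I_0$, it can be applied to piecewise smooth functions whose jumps lie in $I_0$. Our third main result is the following.

\begin{thm}\label{thm:strong}
Assume Hypothesis \ref{hyp:H}, let $\chi\in\hat G$, and let $a<b$ be $G$-non-stationary energies. Then
\begin{equation}\label{eq:strong}
 N_\chi([a,b];h)=d_\chi m_\chi(2\pi h)^{-d}\,\nu\big(H^{-1}([a,b])\big)+\cO(h^{1-d}),
\end{equation}
uniformly for $a,b$ in compact subsets of $I_0$. If $a$ and $b$ are $G$-aperiodic, the remainder in \eqref{eq:strong} equals
\[
 d_\chi(2\pi h)^{1-d}\cL_1(\one_{[a,b]})+o(h^{1-d}).
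\]
If $\hat H$ is even, then $\cL_1(\one_{[a,b]})=\sum_{Y\ \mathrm{wall}}c_Y(W_\chi)\,\nu_Y(H^{-1}([a,b]))$.
\end{thm}

\begin{rem}
The remainder in \eqref{eq:strong} is optimal for every compact $G\subset O(n)$, $n\ge1$, and every $\chi$ with $m_\chi>0$. For $H=|z|^2/2$ the eigenvalues lie in $h(\N+n/2)$. So $N_\chi([-1,1];h)$ stays constant while $1/h$ runs through intervals of length one. On each of these the leading term changes by an amount of order $h^{1-d}$.
\end{rem}

\begin{rem}
By uniformity, \eqref{eq:strong} is an asymptotic formula for every window which shrinks to an energy $E\in I_0$ with $w_0(E)>0$, as long as $(b-a)/h\to\infty$. By Remark \ref{rem:ns}, for Schrödinger operators the condition $E\in I_0$ is the regular value condition of \cite{KR15}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Let $0\le\zeta\in C_0^\infty(I)$ and $E\in I_0$, and let $\zeta_E$ be either $\zeta\one_{]-\infty,E]}$ or $\zeta\one_{]-\infty,E[}$. We show that
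\begin{equation}\label{eq:half}
 \Tr\zeta_E(\hat H_\chi)=d_\chi(2\pi h)^{-d}\big(\cL_0(\zeta_E)+2\pi h\,\cL_1(\zeta_E)\big)+R,
\end{equation}
where $R=\cO(h^{1-d})$ locally uniformly in $E$, and $R=o(h^{1-d})$ if $E$ is $G$-aperiodic. The theorem follows by taking $\zeta=1$ near $[a,b]$, subtracting, and inserting the coefficients from Theorem \ref{thm:weak}. The part of $\zeta$ supported away from $E$ is covered by Theorem \ref{thm:weak}, so we may assume that $\supp\zeta\subset I_0$.

Put $\Theta(s)=\int_{-\infty}^s\gamma$, and for $T\ge T_0$ let
\[
 N_T(E)=\Tr\big(\zeta(\hat H_\chi)\,\Theta(T(E-\hat H_\chi)/h)\big).
\]
We have $\hat\gamma(0)=1$ and $\hat\gamma'(0)=0$. So Theorem \ref{thm:zero} gives, uniformly in $E$,
\[
 N_{T_0}'(E)=h^{-1}\rho^\chi_{E,h}\big(T_0\gamma(T_0\,\cdot)\big)=d_\chi(2\pi h)^{-d}\big((\zeta w_0)(E)+2\pi h\,(\zeta w_1)(E)+\cO(h^2)\big).
\]
At a fixed point to the left of $\supp\zeta$ we have $N_{T_0}=\cO(h^\infty)$. Integrating from there, we see that $N_{T_0}(E)$ equals the explicit terms in \eqref{eq:half} up to $\cO(h^{2-d})$.

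Choose $\tilde\gamma\in\mathcal S(\R)$ with Fourier support in $[-1,1]$ and $\tilde\gamma\ge|\one_{[0,\infty[}-\Theta|$. Since $\Theta(0)=\frac12$, this function also bounds $|\one_{]0,\infty[}-\Theta|$. Hence
\begin{equation}\label{eq:taub}
 |\Tr\zeta_E(\hat H_\chi)-N_T(E)|\le\rho^\chi_{E,h}\big(\tilde\gamma(T\,\cdot)\big).
\end{equation}
For $T=T_0$ the right hand side is $\cO(h^{1-d})$ by Theorem \ref{thm:zero}. This proves the first bound on $R$.

Let now $E$ be $G$-aperiodic and $T>T_0$. The function $f=\Theta(T\,\cdot)-\Theta(T_0\,\cdot)$ is an odd Schwartz function. Its Fourier transform has compact support, because that of $f'$ does. Proposition \ref{prop:long} gives
\[
 N_T(E)-N_{T_0}(E)=\rho^\chi_{E,h}(f)=o(h^{1-d}).
\]
The same proposition bounds the right hand side of \eqref{eq:taub} by $CT^{-1}h^{1-d}+o(h^{1-d})$, with $C$ independent of $T$. Thus $\limsup_{h\to0}h^{d-1}|R|\le C/T$ for every $T>T_0$.
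\end{proof}

\begin{cor}\label{cor:elliptic}
Let $X$ be closed and let $\cP$ be as in Example \ref{ex:ell}. As $\lambda\to\infty$, the number of eigenvalues of $\cP$ on $L^2_\chi(X)$ which do not exceed $\lambda$ is
\[
 \frac{d_\chi m_\chi}{(2\pi)^d}\,\nu(\{p\le1\})\,\lambda^{d/m}+\cO\big(\lambda^{(d-1)/m}\big).
\]
If $d\ge1$ and the energy $1$ is $G$-aperiodic for $H=|\xi|^2$, then the number of eigenvalues of $-\Delta$ on $L^2_\chi(X)$ which do not exceed $\lambda^2$ is
\[
 \frac{d_\chi m_\chi\,\omega_d}{(2\pi)^d}\Vol(X_{\rm reg}/G)\,\lambda^d+\frac{d_\chi\,\omega_{d-1}}{(2\pi)^{d-1}}\sum_{Y\ \mathrm{wall}}c_Y(W_\chi)\Vol(Y/G)\,\lambda^{d-1}+o(\lambda^{d-1}),
\]
where $\omega_k$ is the volume of the unit ball in $\R^k$.
\end{cor}

\begin{proof}
Put $h=\lambda^{-1/m}$ and $\hat H=h^m\cP$. By Remark \ref{rem:ns} we have $1\in I_0$. On $[0,\infty[$ write $\one_{[0,1]}=f+\zeta\one_{]-\infty,1]}$, where $f\in C_0^\infty(\R)$ equals $1$ near $0$ and $0\le\zeta\in C_0^\infty(]0,\infty[)$. By Example \ref{ex:ell}, $f(\hat H)\in\Psi(X)$. Apply Theorem \ref{thm:trace} to this operator and \eqref{eq:half} to the other summand. The second statement is Theorem \ref{thm:strong} for $\hat H=-h^2\Delta$, $h=1/\lambda$ and $[a,b]=[-1,1]$.
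\end{proof}

We close with a case in which the second term can be checked by hand.

\begin{exmpl}
Consider the oscillator of \cite[Example 4.1]{Wei14},
\[
 H=\tfrac12\big(|\xi|^2+\alpha^2(x_1^2+x_2^2)+\beta^2x_3^2\big),\qquad \alpha,\beta>0,\quad\alpha/\beta\notin\mathbb Q,
\]
with $G=SO(2)$ rotating $(x_1,x_2)$ and $\chi(\theta)=e^{ik\theta}$. Here $d=2$. The $x_3$-axis is the only wall, and $c_Y(W_\chi)=-|k|/2$. Every $E>0$ is $G$-non-stationary. It is also $G$-aperiodic, since a relative periodic point of $\Omega_0$ satisfies $x_3=\xi_3=0$ or $x_1=x_2=\xi_1=\xi_2=0$. We have $\nu(\{H\le E\})=\pi^2E^2/(\alpha\beta)$ and $\nu_Y(\{H\le E\})=2\pi E/\beta$. Theorem \ref{thm:strong} gives
\[
 N_\chi([-1,E];h)=\frac{E^2}{4\alpha\beta h^2}-\frac{|k|E}{2\beta h}+o(h^{-1}).
\]
The eigenvalues are $h\alpha(2j+|k|+1)+h\beta(l+\frac12)$ with $j,l\in\N$. Counting these lattice points in a triangle of irrational slope gives $(E/h-\alpha|k|)^2/(4\alpha\beta)+o(h^{-1})$, which is the same.
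\end{exmpl}

\begin{thebibliography}{Ram17}

\bibitem[BV15]{BV15} N. Berline and M. Vergne, \emph{Local asymptotic Euler-Maclaurin expansion for Riemann sums over a semi-rational polyhedron}, arXiv:1502.01671.

\bibitem[Bre72]{Bre72} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[BtD85]{BtD85} T. Bröcker and T. tom Dieck, \emph{Representations of compact Lie groups}, Springer, 1985.

\bibitem[BH79]{BH79} J. Brüning and E. Heintze, \emph{Representations of compact Lie groups and elliptic operators}, Invent. Math. 50 (1979).

\bibitem[BH84]{BH84} J. Brüning and E. Heintze, \emph{The asymptotic expansion of Minakshisundaram-Pleijel in the equivariant case}, Duke Math. J. 51 (1984).

\bibitem[BS88]{BS88} J. Brüning and H. Schröder, \emph{On the absence of log terms in the constant curvature case}, Asymptotic Anal. 1 (1988).

\bibitem[BGU07]{BGU07} D. Burns, V. Guillemin and A. Uribe, \emph{The spectral density function of a toric variety}, arXiv:0706.3039.

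\bibitem[Cas06]{Cas06} R. Cassanas, \emph{Reduced Gutzwiller formula with symmetry: case of a Lie group}, J. Math. Pures Appl. 85 (2006).

\bibitem[CR09]{CR09} R. Cassanas and P. Ramacher, \emph{Reduced Weyl asymptotics for pseudodifferential operators on bounded domains II. The compact group case}, J. Funct. Anal. 256 (2009).

\bibitem[Cha88]{Cha88} A.-M. Charbonnel, \emph{Comportement semi-classique du spectre conjoint d'opérateurs pseudodifférentiels qui commutent}, Asymptotic Anal. 1 (1988).

\bibitem[DS99]{DS99} M. Dimassi and J. Sjöstrand, \emph{Spectral asymptotics in the semi-classical limit}, Cambridge University Press, 1999.

\bibitem[Don78]{Don78} H. Donnelly, \emph{$G$-spaces, the asymptotic splitting of $L^2(M)$ into irreducibles}, Math. Ann. 237 (1978).

\bibitem[DG75]{DG75} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

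\bibitem[EH91]{EH91} Z. El Houakmi and B. Helffer, \emph{Comportement semi-classique en présence de symétries: action d'un groupe de Lie compact}, Asymptotic Anal. 5 (1991).

\bibitem[Fol89]{Fol89} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem[GS07]{GS07} V. Guillemin and S. Sternberg, \emph{Riemann sums over polytopes}, Ann. Inst. Fourier 57 (2007).

\bibitem[GU90]{GU90} V. Guillemin and A. Uribe, \emph{Reduction and the trace formula}, J. Differential Geom. 32 (1990).

\bibitem[HR83]{HR83} B. Helffer and D. Robert, \emph{Calcul fonctionnel par la transformation de Mellin et opérateurs admissibles}, J. Funct. Anal. 53 (1983).

\bibitem[Hör68]{Hor68} L. Hörmander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).

\bibitem[Ivr80]{Ivr80} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the Laplace-Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980).

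\bibitem[Ivr98]{Ivr98} V. Ivrii, \emph{Microlocal analysis and precise spectral asymptotics}, Springer, 1998.

\bibitem[KR15]{KR15} B. Küster and P. Ramacher, \emph{Semiclassical analysis and symmetry reduction I. Equivariant Weyl law for invariant Schrödinger operators on compact manifolds}, arXiv:1508.03540.

\bibitem[KR19]{KR19} B. Küster and P. Ramacher, \emph{Asymptotic expansion of generalized Witten integrals for Hamiltonian circle actions}, arXiv:1910.04752.

\bibitem[PR85]{PR85} V. Petkov and D. Robert, \emph{Asymptotique semi-classique du spectre d'hamiltoniens quantiques et trajectoires classiques périodiques}, Comm. Partial Differential Equations 10 (1985).

\bibitem[Ram16]{Ram16} P. Ramacher, \emph{Singular equivariant asymptotics and Weyl's law}, J. Reine Angew. Math. 716 (2016), arXiv:1001.1515.

\bibitem[Ram17]{Ram17} P. Ramacher, \emph{The equivariant spectral function of an invariant elliptic operator. $L^p$-bounds, caustics, and concentration of eigenfunctions}, arXiv:1512.02193.

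\bibitem[Ric10]{Ric10} K. Richardson, \emph{Traces of heat operators on Riemannian foliations}, Trans. Amer. Math. Soc. 362 (2010), arXiv:0710.1324.

\bibitem[Sch75]{Sch75} G. W. Schwarz, \emph{Smooth functions invariant under the action of a compact Lie group}, Topology 14 (1975).

\bibitem[SL91]{SL91} R. Sjamaar and E. Lerman, \emph{Stratified symplectic spaces and reduction}, Ann. of Math. 134 (1991).

\bibitem[Sta82]{Sta82} R. P. Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).

\bibitem[Str72]{Str72} R. S. Strichartz, \emph{A functional calculus for elliptic pseudo-differential operators}, Amer. J. Math. 94 (1972).

\bibitem[Tay81]{Tay81} M. E. Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

\bibitem[Wei14]{Wei14} T. Weich, \emph{Equivariant spectral asymptotics for $h$-pseudodifferential operators}, J. Math. Phys. 55 (2014). Numbering refers to the arXiv version.

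\bibitem[Zw12]{Zw12} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
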